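\documentclass{article}

\usepackage{mathtools,amssymb,amsthm}
\usepackage[numbers,sort&compress]{natbib}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\kl}[2]{\operatorname{D}(#1\,\|\,#2)}
\newcommand{\FI}[2]{\operatorname{FI}(#1\,\|\,#2)}
\newcommand{\dd}{\,\mathrm{d}}

\title{The attractor of reversible particle systems in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
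\maketitle

\begin{abstract}
We prove that every weak limit point of a finite-range reversible particle system on $\ZZ^2$ is a reversible measure, whatever the initial law. In particular, planar Glauber dynamics approach the set of Gibbs measures at every temperature, and converge whenever the Gibbs measure is unique. This determines the attractor of the dynamics, which was left open by the theorems of Holley and Stroock on stationary measures and of Jahnel and K\"oppl on periodic orbits. The result is quantitative: at every large time $t$, the law in a fixed window is within relative entropy $O(1/\log\log t)$ of a reweighted finite-volume equilibrium. The key estimate says that the law becomes insensitive to shifts in time, uniformly in the initial condition. We show that this estimate fails on $\ZZ^3$.
\end{abstract}

\section{Introduction}
Glauber dynamics are the standard model for the relaxation of a spin system to equilibrium.
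In the basic example, a configuration $\sigma \in \{\pm 1\}^{\ZZ^d}$ evolves by flipping the spin at $x$ at rate
\begin{equation}\label{eq:ising}
	\Big(1 + \exp\Big(2\beta \sigma_x \sum_{y \sim x} \sigma_y\Big)\Big)^{-1}\,.
\end{equation}
Write $\mu_t$ for the law at time $t$.
In a finite box, the relative entropy of $\mu_t$ with respect to the Gibbs measure decreases to zero.
On the whole lattice there may be many Gibbs measures, and the relative entropy is typically infinite.

If the dynamics and the initial law are translation invariant, one can use entropy per site instead, and every limit point of $\mu_t$ is then Gibbs~\citep{holley}.
Without translation invariance, Holley and Stroock~\citep{holley-stroock} proved that in dimensions one and two every \emph{stationary} measure is Gibbs.
This identifies the limit points of the averages $\frac 1t \int_0^t \mu_s \dd s$, but not those of $\mu_t$.
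The distinction matters, since there are particle systems that have a unique stationary measure and do not converge to it~\citep{jahnel-kulske}.
On the line, all limit points are stationary by a theorem of Mountford~\citep{mountford}.
In the plane, Jahnel and K\"oppl~\citep{jahnel-koppl} excluded periodic orbits for reversible dynamics, and the general question remained: must $\mu_t$ itself approach the set of Gibbs measures?
We show that it must, for all interactions of finite range.

An example indicates what form the answer can take.
Run~\eqref{eq:ising} on $\ZZ^2$ at low temperature, starting from concentric annuli of alternating sign whose widths grow very quickly.
Near the origin, $\mu_t$ comes close to the plus phase and to the minus phase infinitely often, so it has no limit.
The most one can ask is that it be close, at each large time, to \emph{some} mixture of equilibrium states.
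Niles-Weed~\citep{niles-weed} showed that conclusions of this kind follow from a bound on Fisher information: if the components of a mixture satisfy log-Sobolev inequalities, then Fisher information controls the relative entropy to a reweighted version of the mixture.

Our main theorem gives such a conclusion in infinite volume and at every time.
For a finite window $\Lambda \subset \ZZ^2$, let $\cC_\Lambda$ be the set of mixtures of finite-volume Gibbs measures, with arbitrary weights on the boundary conditions.
Then the marginal $\mu_t^\Lambda$ satisfies
\begin{equation}\label{eq:taste}
	\inf_{\tilde \pi \in \cC_\Lambda} \kl{\mu_t^\Lambda}{\tilde \pi} \leq \frac{C_\Lambda}{\log \log t}
\end{equation}
for every initial law.
We need no monotonicity, mixing condition or translation invariance.
With the appropriate definition of $\cC_\Lambda$, the bound also holds for conservative and kinetically constrained dynamics.

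The main step is to compare $\mu_t$ with $\mu_{t+s}$.
For a reversible chain, the squared Hellinger distance between the two is at most $(s/t)^2$ times the entropy available for dissipation.
Only a box of side $O(t)$ influences the origin by time $t$, and it holds entropy $O(t^d)$, so $d = 2$ is exactly the borderline case.
We gain two logarithmic factors.
For Glauber dynamics, the reweighted log-Sobolev inequality shows that the entropy per site soon falls to $O(1/\log t)$, at any temperature.
For all reversible dynamics, the shift can also be spread over $\log t$ scales.
In three dimensions the light cone holds enough entropy to run an accurate clock, and we construct one in Section~\ref{sec:clock}.

\section{Preliminaries and prior work}\label{sec:prelim}
Let $S$ be a finite set and $\Omega = S^{\ZZ^d}$.
Fix an integer $r \geq 1$ and put $B_x = x + [-r, r]^d$.
Let $(\Phi_A)$ be a uniformly bounded potential with $\Phi_A = 0$ when $A$ has diameter greater than $r$.
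For finite $\Lambda \subset \ZZ^d$, define a probability measure on $S^\Lambda$ by
\begin{equation*}
	\pi_\Lambda(\sigma) \propto \exp\Big(- \sum_{A \subseteq \Lambda} \Phi_A(\sigma)\Big)\,.
\end{equation*}
Changing one spin changes $\pi_\Lambda$ by a bounded factor.
Hence every probability measure $\nu$ on $S^\Lambda$ satisfies
\begin{equation}\label{eq:volume}
	\kl{\nu}{\pi_\Lambda} \leq C |\Lambda|\,.
\end{equation}
We consider generators of the form
\begin{equation*}
	\cL = \sum_{x \in \ZZ^d} \cL_x\,, \qquad \cL_x \varphi(\sigma) = \sum_{\sigma'} c_x(\sigma, \sigma') \big(\varphi(\sigma') - \varphi(\sigma)\big)\,.
\end{equation*}

\begin{assumption}\label{assume:main}
	The rate $c_x(\sigma, \sigma')$ vanishes unless $\sigma$ and $\sigma'$ agree outside $B_x$, and it then depends only on their restrictions to $B_x$.
	Moreover, $\sum_{\sigma'} c_x(\sigma, \sigma') \leq 1$, and
	\begin{equation*}
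		\pi_\Lambda(\sigma) c_x(\sigma, \sigma') = \pi_\Lambda(\sigma') c_x(\sigma', \sigma) \quad \text{for all finite $\Lambda \supseteq B_x$ and $\sigma, \sigma' \in S^\Lambda$.}
	\end{equation*}
\end{assumption}

After enlarging $r$ and rescaling time, this covers heat-bath, Metropolis and Kawasaki dynamics, as well as kinetically constrained models.
We say that the dynamics are of \emph{Glauber type} if $\cL_x$ changes only the spin at $x$, and every such change has rate at least some $c_0 > 0$.

The operator $\cL$ generates a Feller semigroup $(P_t)$, for which the local functions form a core~\citep[Chapter I]{liggett}.
The process can be built from independent rate-one Poisson clocks, one at each site: when the clock at $x$ rings, the spins in $B_x$ are updated according to $c_x$, using a fresh uniform random variable.

For finite $\Lambda$, let $\Lambda^\circ = \{x : B_x \subseteq \Lambda\}$.
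The operator $\sum_{x \in \Lambda^\circ} \cL_x$ generates a Markov chain on $S^\Lambda$ that is reversible with respect to $\pi_\Lambda$.
We denote its semigroup by $P^\Lambda_t$ and its Dirichlet form by
\begin{equation*}
	\cE_\Lambda(g) = \frac 12 \sum_{x \in \Lambda^\circ} \sum_{\sigma, \sigma' \in S^\Lambda} \pi_\Lambda(\sigma) c_x(\sigma, \sigma') \big(g(\sigma') - g(\sigma)\big)^2\,.
\end{equation*}

\begin{definition}
	The Fisher information of a probability measure $\nu = f \pi_\Lambda$ is $\FI{\nu}{\pi_\Lambda} = \cE_\Lambda(\sqrt f)$.
	The set $\cC_\Lambda$ of \emph{reweighted equilibria} is the convex hull of the measures $\pi_\Lambda(\cdot \mid E)$, where $E$ ranges over the communicating classes of $P^\Lambda_t$.
\end{definition}

For dynamics of Glauber type, a class is specified by the spins in $\Lambda \setminus \Lambda^\circ$, and $\pi_\Lambda(\cdot \mid E)$ is the Gibbs measure in $\Lambda^\circ$ with that boundary condition.

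We use the reweighted log-Sobolev inequality in the case of disjoint components.

\begin{proposition}[{\citep[Theorem 3.3]{niles-weed}}]\label{prop:reweighted}
	Let $\pi$ be a positive probability measure on a finite set, and let $\cE$ be the Dirichlet form of a $\pi$-reversible chain.
	Given a partition $(E_i)$, put $w_i = \pi(E_i)$ and $\pi_i = \pi(\cdot \mid E_i)$.
	Suppose that there are Dirichlet forms $\cE_i$ for the $\pi_i$ such that $\sum_i w_i \cE_i \leq \cE$ and $\kl{f \pi_i}{\pi_i} \leq K \cE_i(\sqrt f)$ for all probability densities $f$.
	Then for every probability measure $\nu = f \pi$, with $\lambda_i = \nu(E_i)$,
	\begin{equation*}
		\kl{\nu}{\textstyle\sum_i \lambda_i \pi_i} = \kl{\nu}{\pi} - \kl{\lambda}{w} \leq K \cE(\sqrt f)\,.
	\end{equation*}
\end{proposition}

\subsection{Prior work}
The free energy method is due to Holley~\citep{holley}.
Its extensions to general dynamics concern translation-invariant measures; see~\citep{jahnel-koppl-dgvp} and the references there.
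The results closest to ours are those of Holley and Stroock~\citep{holley-stroock} and Jahnel and K\"oppl~\citep{jahnel-koppl}.
The latter authors consider the inclusions
\begin{equation*}
	\{\text{Gibbs}\} \subseteq \{\text{stationary}\} \subseteq \{\text{time-periodic}\} \subseteq \{\text{limit points}\}\,,
\end{equation*}
call the last set the attractor, and prove that the first three sets coincide for reversible dynamics with positive rates in $d \leq 2$.
We prove that all four coincide.
Their theorem allows some interactions of infinite range, which ours does not, while ours allows vanishing rates.
Lemma~\ref{lem:average} below is a time-averaged and quantitative form of the argument of~\citep{holley-stroock}; time averaging was also used in~\citep{jahnel-koppl}.
For finite chains, the consequences of a small time-averaged dissipation were studied in~\citep{locally-stationary}.

The comparison of a particle system with a slightly faster copy of itself goes back to Mountford~\citep{mountford} and to Ram\'irez and Varadhan~\citep{ramirez-varadhan}.
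Their method does not need reversibility, but its cost is proportional to the space-time volume of the light cone, which confines it to $d = 1$.
Under detailed balance, a change of speed can be charged to entropy production instead.
This is the principle behind the thermodynamic uncertainty relations~\citep{barato-seifert,dechant-sasa,liu-gong-ueda}.
Lemma~\ref{lem:shift} is a known inequality of that type (see also~\citep{nishiyama-hasegawa}), and we prove it for completeness.
Spreading a perturbation over many scales is familiar from the Mermin--Wagner theorem~\citep{pfister} and from fluctuation bounds in planar first-passage percolation~\citep{newman-piza}.

\subsection{Notation}
For a probability measure $\mu$ on $\Omega$, we write $\mu_t = \mu P_t$, and $\mu_t^\Lambda$ is its marginal on $S^\Lambda$.
Relative entropy is denoted by $\kl{\cdot}{\cdot}$, and $\kl{\nu}{\cC_\Lambda} = \inf_{\tilde \pi \in \cC_\Lambda} \kl{\nu}{\tilde \pi}$.
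The Hellinger distance is defined by $h^2(\nu, \nu') = \int (\sqrt{\mathrm d\nu} - \sqrt{\mathrm d\nu'})^2$.
It does not increase on passing to marginals, and $h^2$ is at most twice the probability of disagreement in any coupling.
Boxes are always intersected with the lattice, and distances are taken in the supremum norm.
The positive constants $c, C, C_1, \dots$ depend only on $|S|$, $r$, $\sup_A \|\Phi_A\|_\infty$ and, for dynamics of Glauber type, $c_0$.

\section{Main results}
Our first theorem says that at late times a planar reversible system carries almost no local information about the time.

\begin{theorem}\label{thm:shift}
	Let $d = 2$ and suppose that Assumption~\ref{assume:main} holds.
	For every initial law $\mu$, all $t \geq 2$ and $s \geq 0$, and every $\Lambda \subseteq [-\sqrt t, \sqrt t]^2$,
	\begin{equation}\label{eq:shift}
		h^2(\mu_t^\Lambda, \mu_{t+s}^\Lambda) \leq \frac{C (1 + s^2)}{(\log t)^\gamma}\,,
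	\end{equation}
	where $\gamma = 1$ in general and $\gamma = 2$ for dynamics of Glauber type.
\end{theorem}

The proof is in Section~\ref{sec:shift}.
This estimate turns bounds that hold on average over time into bounds that hold at each time.
In Section~\ref{sec:local} we use it to prove~\eqref{eq:taste}.

\begin{theorem}\label{thm:main}
	Let $d = 2$ and suppose that Assumption~\ref{assume:main} holds.
	For every initial law $\mu$ and all $t \geq 20$,
	\begin{equation}\label{eq:fisher}
		\FI{\mu_t^\Lambda}{\pi_\Lambda} \leq \frac{C}{\log \log t} \quad \text{whenever } \Lambda \subseteq \big[-(\log t)^{1/32}, (\log t)^{1/32}\big]^2\,.
	\end{equation}
	Moreover, for every finite $\Lambda$ there is a constant $C_\Lambda$, depending only on $\Lambda$ and the dynamics, such that
	\begin{equation}\label{eq:main}
		\kl{\mu_t^\Lambda}{\cC_\Lambda} \leq \frac{C_\Lambda}{\log \log t}\,.
	\end{equation}
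\end{theorem}

The proof shows that one can take the element of $\cC_\Lambda$ that gives each communicating class the same mass as $\mu_t^\Lambda$ does.
We do not claim that the rates in these theorems are optimal.

\begin{corollary}\label{cor:attractor}
	Let $d = 2$ and suppose that Assumption~\ref{assume:main} holds.
	\begin{enumerate}
		\item For any initial laws $\mu^{(n)}$ and any times $t_n \to \infty$, every weak limit point of $\mu^{(n)} P_{t_n}$ is reversible, and hence stationary.
		\item For dynamics of Glauber type, every such limit point is a Gibbs measure for $\Phi$.
		\item If the dynamics are of Glauber type and $\Phi$ has a unique Gibbs measure $\pi$, then $\sup_\sigma |P_t \varphi(\sigma) - \pi(\varphi)| \to 0$ for every continuous $\varphi$.
	\end{enumerate}
\end{corollary}

\begin{proof}
	Let $\nu$ be a limit point.
	The set $\cC_\Lambda$ is closed, so~\eqref{eq:main} and Pinsker's inequality give $\nu^\Lambda \in \cC_\Lambda$ for every finite $\Lambda$.
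	Each element of $\cC_\Lambda$ satisfies detailed balance for every $c_x$ with $x \in \Lambda^\circ$.
	Hence $\nu(\varphi \cL \psi) = \nu(\psi \cL \varphi)$ for all local $\varphi$ and $\psi$, and $\nu$ is reversible~\citep[Section II.5]{liggett}.
	For dynamics of Glauber type, the relations $\nu^\Lambda \in \cC_\Lambda$ are the Dobrushin--Lanford--Ruelle equations.
	If the third claim failed along a sequence $(\sigma_n, t_n)$, then by compactness $\delta_{\sigma_n} P_{t_n}$ would have a limit point other than $\pi$, contradicting the second.
\end{proof}

\begin{remark}
	Below the critical temperature, the Gibbs measures of the planar Ising and Potts ferromagnets are the mixtures of the pure phases~\citep{aizenman,higuchi,potts-gibbs}.
	The law of their Glauber dynamics therefore approaches this simplex, uniformly in the initial condition.
	The annuli of the introduction show that the weights need not converge.
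	The critical Potts models with three and four states have a unique Gibbs measure~\citep{potts-critical}, so their Glauber dynamics converge from every configuration.
\end{remark}

\section{The cost of a shift in time}\label{sec:shift}
We begin with the estimate for finite chains.

\begin{lemma}\label{lem:shift}
	Let $\nu_t$ be the law at time $t$ of a finite Markov chain that is reversible with respect to a positive probability measure $\pi$.
	Then for $t > 0$ and $s \geq 0$,
	\begin{equation*}
		h^2(\nu_t, \nu_{t+s}) \leq \frac{s^2}{8 t^2} \kl{\nu_0}{\pi}\,.
	\end{equation*}
\end{lemma}

\begin{proof}
	After discarding the communicating classes that have no mass, we may assume that $\nu_t > 0$ for all $t > 0$.
	Let $u = \partial_t \log \nu_t$ and $J(t) = \nu_t(u^2)$.
	Write $L$ for the generator and $c$ for the rates.
	For an ordered pair of states $(\sigma, \sigma')$, put
	\begin{equation*}
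		p = \nu_t(\sigma) c(\sigma, \sigma')\,, \qquad p' = \nu_t(\sigma') c(\sigma', \sigma)\,, \qquad \nabla u = u(\sigma') - u(\sigma)\,.
	\end{equation*}
	The sums below run over ordered pairs with positive rate.
	Both $\nu_t$ and $\partial_t \nu_t = u \nu_t$ solve the forward equation, so
	\begin{equation*}
		J' = \nu_t\big(2 u L u - L(u^2)\big) = - G\,, \qquad \text{where } G := \sum p\, (\nabla u)^2\,.
	\end{equation*}
	By reversibility,
	\begin{equation*}
		\Sigma := - \frac{d}{dt} \kl{\nu_t}{\pi} = \frac 12 \sum (p - p') \log \frac{p}{p'} \geq \sum \frac{(p - p')^2}{p + p'}\,.
	\end{equation*}
	The Cauchy--Schwarz inequality gives
	\begin{equation*}
		J = \nu_t(L u) = \frac 12 \sum (p - p') \nabla u \leq \sqrt{\Sigma G/2}\,.
	\end{equation*}
	Therefore $(t^2 J)' \leq t \sqrt{2 \Sigma G} - t^2 G \leq \Sigma/2$.
	Each $\nu_t(\sigma)$ is analytic in $t$, so $t^2 J(t) = \sum_\sigma (t \, \partial_t \nu_t(\sigma))^2/\nu_t(\sigma)$ tends to zero as $t \to 0$.
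	Integrating yields $t^2 J(t) \leq \frac 12 \kl{\nu_0}{\pi}$.
	Since the curve $t \mapsto \sqrt{\nu_t}$ has speed $\frac 12 \sqrt{J(t)}$ in $\ell^2$, the claim follows.
\end{proof}

For dynamics of Glauber type, reweighting improves on the bound~\eqref{eq:volume} after a waiting period.

\begin{lemma}\label{lem:entropy}
	Suppose that $d = 2$ and the dynamics are of Glauber type.
	If $V$ is a square of side at least $u \geq 2$, then every probability measure $\nu$ on $S^V$ satisfies
	\begin{equation*}
		\kl{\nu P^V_u}{\pi_V} \leq \frac{C |V|}{\log u}\,.
	\end{equation*}
\end{lemma}

\begin{proof}
	Let $1 \leq \ell \leq u$ be an integer.
	Cut $V^\circ$ into rectangles with sides at most $\ell$, separated by corridors of width $r$.
	Let $W$ be the union of the corridors and $V \setminus V^\circ$, so that $|W| \leq C |V|/\ell$.
	Partition $S^V$ according to the spins in $W$.
	Each component of $\pi_V$ is a product of Gibbs measures on the rectangles, and each weight is at least $e^{-C|W|}$.
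	We equip a component with the Dirichlet form of the updates inside the rectangles.
	The weighted sum of these forms is at most $\cE_V$.

	We recall the standard bound for one rectangle, with Gibbs measure $\rho$ (see~\citep{martinelli}).
	Join two configurations $\sigma$ and $\eta$ by changing the spins in lexicographic order.
	Let $\sigma^i$ and $\eta^i$ be obtained by exchanging the first $i$ spins of $\sigma$ and $\eta$.
	The map $(\sigma, \eta) \mapsto (\sigma^i, \eta^i)$ is a bijection.
	Only $O(\ell)$ interactions cross the cut, so $\rho(\sigma) \rho(\eta) \leq e^{C\ell} \rho(\sigma^i) \rho(\eta^i)$.
	Applying the Cauchy--Schwarz inequality along these paths gives a Poincar\'e inequality with constant $e^{C \ell}$.
	The log-Sobolev constant exceeds the Poincar\'e constant by a factor of at most $C(1 + \log (1/\min \rho)) \leq C \ell^2$, and it is preserved under products~\citep{diaconis-saloff-coste}.
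	Thus every component satisfies a log-Sobolev inequality with constant $e^{C_1 \ell}$.

	Proposition~\ref{prop:reweighted} and the bound $\kl{\lambda}{w} \leq C|W|$ now give, for every probability measure $\nu'$,
	\begin{equation}\label{eq:defective}
		\kl{\nu'}{\pi_V} \leq \frac{C |V|}{\ell} + e^{C_1 \ell} \FI{\nu'}{\pi_V}\,.
	\end{equation}
	Because $(a - b) \log (a/b) \geq 4 (\sqrt a - \sqrt b)^2$, relative entropy decreases along the chain at a rate of at least four times the Fisher information.
	By~\eqref{eq:volume}, there is therefore a time $u' \leq u$ with $\FI{\nu P^V_{u'}}{\pi_V} \leq C |V|/u$.
	For large $u$, choose $\ell$ of order $\log u$ with $e^{C_1 \ell} \leq \sqrt u$, apply~\eqref{eq:defective} at time $u'$, and use the monotonicity of relative entropy.
	For bounded $u$, the claim follows from~\eqref{eq:volume}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shift}]
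	Since $h^2 \leq 2$, we may assume that $t$ is large and that $s \leq \sqrt t$.
	Put
	\begin{equation*}
		m = \lfloor \tfrac 12 \log_2 t \rfloor\,, \qquad \tau_k = \frac{2^{-k} t}{1 - 2^{-m}}\,, \qquad V_k = [-A \tau_k, A \tau_k]^2 \qquad (1 \leq k \leq m)\,,
	\end{equation*}
	where $A$ is a large constant.
	Then $\sum_k \tau_k = t$ and $\tau_k \geq \sqrt t$.
	Divide $[0, t]$ into successive stages of lengths $\tau_1, \dots, \tau_m$, and divide $[0, t + s]$ into stages of lengths $\tau_1 + s/m, \dots, \tau_m + s/m$.
	In both cases, at most $3 \tau_k$ units of time remain when stage $k$ begins.

	We first truncate the two evolutions by ignoring, during stage $k$, all clocks outside $V_k^\circ$.
	The transition kernels of the truncated stages are
	\begin{equation*}
		K_k = P^{V_k}_{\tau_k} \quad \text{and} \quad K'_k = P^{V_k}_{\tau_k + s/m}\,,
	\end{equation*}
	acting as the identity outside $V_k$.

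	Couple each evolution with its truncation by using the same initial configuration, clocks and uniform variables.
	Suppose that they disagree in $\Lambda$ at the final time.
	Tracing the disagreement backwards produces rings at sites $x_1, \dots, x_n$, occurring in this order, such that the first ring was ignored, consecutive sites are within distance $2r$, and $B_{x_n}$ meets $\Lambda$.
	If the first ring belongs to stage $k$, then $n \geq n_k := \lceil (A - 1) \tau_k/(2r) \rceil$, and the last $n_k$ rings lie in the final $3 \tau_k$ units of time.
	The expected number of such sequences of $n_k$ rings is at most
	\begin{equation*}
		C t \, \frac{\big(3 (4r + 1)^2 \tau_k\big)^{n_k}}{n_k!} \leq C t e^{-\tau_k}\,,
	\end{equation*}
	provided that $A$ is large enough in terms of $r$.
	Truncation thus moves each of the two marginals on $\Lambda$ by a squared Hellinger distance of at most $C m t e^{-\sqrt t} \leq C/(\log t)^2$.

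	Next we compare the truncated evolutions one stage at a time.
	Lemma~\ref{lem:shift} and~\eqref{eq:volume} give, for every $\sigma$,
	\begin{equation*}
		h^2(\delta_\sigma K_k, \delta_\sigma K'_k) \leq \frac{(s/m)^2}{8 \tau_k^2} \, C |V_k| \leq \frac{C s^2}{m^2}\,.
	\end{equation*}
	The last inequality is where we use $d = 2$.
	For dynamics of Glauber type, apply Lemma~\ref{lem:shift} instead with initial law $\delta_\sigma P^{V_k}_{\tau_k/2}$ and time $\tau_k/2$.
	By Lemma~\ref{lem:entropy}, the bound improves by a factor of order $\log \tau_k \geq c m$.
	In either case,
	\begin{equation*}
		h^2(\delta_\sigma K_k, \delta_\sigma K'_k) \leq \varepsilon := \min\{2, C s^2/m^{1 + \gamma}\}\,.
	\end{equation*}

	Finally, consider the joint laws of the configurations at time zero and at the ends of the $m$ stages.
	Integrating out the stages from last to first shows that their Hellinger affinity, which equals $1 - h^2/2$, is at least $(1 - \varepsilon/2)^m$.
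	Hence
	\begin{equation*}
		h^2(\mu K_1 \cdots K_m, \mu K'_1 \cdots K'_m) \leq m \varepsilon \leq C s^2/m^\gamma\,.
	\end{equation*}
	The triangle inequality gives~\eqref{eq:shift}.
\end{proof}

\section{Local Fisher information and convergence to a reweighted equilibrium}\label{sec:local}
The remaining ingredient is a bound on the time average of the Fisher information in a window.

\begin{lemma}\label{lem:average}
	Let $d = 2$ and suppose that Assumption~\ref{assume:main} holds.
	For every $\mu$, all $t \geq 0$ and $s \geq 2$, and every $\Lambda \subseteq [-s^{1/8}, s^{1/8}]^2$,
	\begin{equation*}
		\frac 1s \int_t^{t+s} \FI{\mu_u^\Lambda}{\pi_\Lambda} \dd u \leq \frac{C}{\log s}\,.
	\end{equation*}
\end{lemma}

\begin{proof}
	Fix a time $u$ and a finite set $V$.
	For $a, b \in S^V$, define the flux
	\begin{equation*}
		q_x(a, b) = \int \sum_{\sigma'} c_x(\sigma, \sigma') \mathbf 1\{\sigma_V = a,\ \sigma'_V = b\} \, \mu_u(\mathrm d \sigma)\,,
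	\end{equation*}
	and put
	\begin{equation*}
		I_x(V) = \frac 12 \sum_{a, b} \Big(\sqrt{q_x(a, b)} - \sqrt{q_x(b, a)}\Big)^2 \in [0, 1]\,.
	\end{equation*}
	This is half the squared Hellinger distance between the flux and its reversal, so it is nondecreasing in $V$.
	If $x \in V^\circ$, then $q_x(a, b) = \mu_u^V(a) c_x(a, b)$, and detailed balance gives
	\begin{equation}\label{eq:sum}
		\FI{\mu_u^V}{\pi_V} = \sum_{x \in V^\circ} I_x(V)\,.
	\end{equation}
	In particular, the Fisher information is nondecreasing in $V$ and is at most $|V|$.
	We may therefore assume that $s$ is large.

	The spins in $V$ change at a bounded rate, so the support of $\mu_u^V$ can only grow with $u$.
	Outside a finite set of times it is locally constant, and then no flux enters or leaves it.
	At such times, writing $f = \mu_u^V/\pi_V$, we have
	\begin{equation}\label{eq:balance}
		\frac{d}{du} \kl{\mu_u^V}{\pi_V} = \sum_x \sum_{a, b} q_x(a, b) \log \frac{f(b)}{f(a)}\,.
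	\end{equation}
	Abbreviate $q = q_x(a, b)$ and $q' = q_x(b, a)$.
	A site $x \in V^\circ$ contributes
	\begin{equation*}
		- \frac 12 \sum_{a, b} (q - q') \log \frac{q}{q'} \leq - 4 I_x(V)
	\end{equation*}
	to~\eqref{eq:balance}.

	The only other contributions come from $\partial V := \{x \notin V^\circ : B_x \cap V \neq \emptyset\}$.
	For such an $x$, if $q > 0$, then $a$ and $b$ agree outside $B_x$ and $q \leq \mu_u^V(a)$.
	Therefore $f(b)/f(a) \leq C \mu_u^V(b)/q$.
	Using $\log z \leq \sqrt z$ and $q - q' \leq 2 \sqrt q (\sqrt q - \sqrt{q'})$, we bound the contribution of $x$ by
	\begin{equation*}
		\sum_{a, b \,:\, q > q'} (q - q') \log \frac{f(b)}{f(a)} \leq C \sum_{a, b \,:\, q > q'} \big(\sqrt q - \sqrt{q'}\big) \sqrt{\mu_u^V(b)} \leq C \sqrt{I_x(V)}\,.
	\end{equation*}
	The last step is the Cauchy--Schwarz inequality, together with the fact that each $b$ is paired with at most $|S|^{|B_x|}$ configurations $a$.

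	Now take $V = \Lambda_j := [-2rj, 2rj]^2$ for $j \geq 1$, and let $F_j$ be the average of~\eqref{eq:sum} over $u \in [t, t+s]$.
	We have $\partial \Lambda_j \subseteq \Lambda_{j+1}^\circ \setminus \Lambda_j^\circ$ and $|\partial \Lambda_j| \leq Cj$.
	By the monotonicity of $I_x$, the time average of $\sum_{x \in \partial \Lambda_j} I_x(\Lambda_j)$ is at most $F_{j+1} - F_j$.
	Integrating~\eqref{eq:balance} and using~\eqref{eq:volume} and the Cauchy--Schwarz inequality, we obtain
	\begin{equation}\label{eq:recursion}
		F_j \leq C_2 \sqrt{j (F_{j+1} - F_j)} + C_2 j^2/s\,.
	\end{equation}

	Let $j_0 = \lceil s^{1/8} \rceil$ and $n = \lfloor s^{1/4} \rfloor$.
	Since $\Lambda \subseteq \Lambda_{j_0}$, it suffices to bound $F_{j_0}$.
	If $F_{j_0} \leq 2 C_2 n^2/s$, we are done.
	Otherwise~\eqref{eq:recursion} gives, with $C_3 = 4 C_2^2$,
	\begin{equation}\label{eq:growth}
		F_{j+1} \geq F_j \Big(1 + \frac{F_j}{C_3 j}\Big) \qquad (j_0 \leq j \leq n)\,.
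	\end{equation}
	Suppose that $F_j > 2 C_3 j$ for some $j_0 \leq j \leq n/2$.
	Then $F_{j+1} \geq 3 F_j > 2 C_3 (j + 1)$, and by induction $F_n \geq 2 C_3 3^{n/2}$.
	For large $s$, this contradicts $F_n \leq |\Lambda_n|$.
	Thus $F_j \leq 2 C_3 j$ throughout this range, and~\eqref{eq:growth} yields
	\begin{equation*}
		\frac{1}{F_j} - \frac{1}{F_{j+1}} \geq \frac{1}{F_j + C_3 j} \geq \frac{1}{3 C_3 j}\,.
	\end{equation*}
	Summing over $j_0 \leq j \leq n/2$ gives $1/F_{j_0} \geq c \log s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
	For bounded $t$, the bound~\eqref{eq:fisher} follows from $\FI{\cdot}{\pi_\Lambda} \leq |\Lambda|$.
	Let $t$ be large and put $s = (\log t)^{1/4}$.
	By Lemma~\ref{lem:average}, there is a time $u \in [t, t+s]$ with $\FI{\mu_u^\Lambda}{\pi_\Lambda} \leq C/\log s$.
	The form $\cE_\Lambda$ is the square of a seminorm, and $\cE_\Lambda(g) \leq 2 |\Lambda| \, \pi_\Lambda(g^2)$.
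	Hence, by Theorem~\ref{thm:shift},
	\begin{align*}
		\FI{\mu_t^\Lambda}{\pi_\Lambda} & \leq 2 \FI{\mu_u^\Lambda}{\pi_\Lambda} + 4 |\Lambda| \, h^2(\mu_t^\Lambda, \mu_u^\Lambda) \\
		& \leq \frac{C}{\log \log t} + C (\log t)^{1/16 + 1/2 - 1}\,.
	\end{align*}
	This proves~\eqref{eq:fisher}.

	Now fix any finite $\Lambda$.
	On each of its finitely many communicating classes, the chain $P_t^\Lambda$ is irreducible, so it satisfies a log-Sobolev inequality with a finite constant~\citep{diaconis-saloff-coste}.
	Let $K_\Lambda$ be the largest of these constants.
	Proposition~\ref{prop:reweighted} gives
	\begin{equation*}
		\kl{\mu_t^\Lambda}{\cC_\Lambda} \leq K_\Lambda \FI{\mu_t^\Lambda}{\pi_\Lambda}\,.
	\end{equation*}
	Thus~\eqref{eq:main} follows from~\eqref{eq:fisher} when $t$ is large in terms of $\Lambda$, and from~\eqref{eq:volume} otherwise.
\end{proof}

\section{An accurate clock in three dimensions}\label{sec:clock}
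We finish by showing that Theorem~\ref{thm:shift} and the first part of Corollary~\ref{cor:attractor} do not extend to $\ZZ^3$.

\begin{theorem}\label{thm:clock}
	There are translation-invariant dynamics on $\ZZ^3$ satisfying Assumption~\ref{assume:main}, a local event $E$, a constant $s > 0$, configurations $\sigma_N$ and times $t_N \to \infty$ such that
	\begin{equation*}
		\delta_{\sigma_N} P_{t_N + s}(E) - \delta_{\sigma_N} P_{t_N}(E) \geq 1/2 \quad \text{for all $N$.}
	\end{equation*}
	In particular, no limit point of $\delta_{\sigma_N} P_{t_N}$ is stationary.
\end{theorem}

The example is a kinetically constrained model, so it is not of Glauber type, and the initial configuration depends on $N$.
Signals travel toward the origin along a tree of wires.
A wire of length $\ell$ blurs the arrival time by about $\sqrt \ell$, and each junction sharpens it again by taking a quantile of many independent arrivals.

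\begin{proof}
	Let $n$ be a large even integer, and put
	\begin{equation*}
		M = n^4\,, \qquad m = n^3\,, \qquad \delta = \frac{1}{8m}\,, \qquad \tau = \log \frac{4}{\delta}\,.
	\end{equation*}
	We require $2 e^{-n^2/8} \leq \delta/4$ and $\sqrt M/(m - 2) \leq 1/2$.
	For $k \geq 1$, let
	\begin{equation*}
		\ell_k = M^k - M^{k-1}\,, \qquad W_k = 2 \big(\tau + 14/\sqrt \delta\big) M^{k/2}\,.
	\end{equation*}
	Choose $0 < q \leq \delta/4$ so small that
	\begin{equation}\label{eq:q}
		(1 + \tau) q + (1 + W_k + \tau) q^{\ell_k} \leq \delta \quad \text{for all $k \geq 1$.}
	\end{equation}

	\emph{The dynamics.}
	Call the third coordinate the height.
	Each site holds $M^2$ cells, and each cell carries a bit and a label.
	Labels never change.
	A label either declares the cell inactive or specifies three things: a set of predecessors one unit higher, at most one successor one unit lower, and a threshold $j \in \{0, \dots, M^2\}$.
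	Predecessors and successors lie within distance one and are given by relative addresses, so there are finitely many labels.

	An active cell is \emph{enabled} if at least $j$ of its predecessors have bit $1$ and its successor, if there is one, has bit $0$.
	The bit of an enabled cell flips from $0$ to $1$ at rate $1$, and from $1$ to $0$ at rate $q$.
	This rule is translation invariant.
	Whether a cell is enabled does not depend on its own bit, so detailed balance holds for the single-site potential that gives weight $1/q$ to each bit $1$.
	After a constant rescaling of time, Assumption~\ref{assume:main} is satisfied.

	\emph{The initial configuration.}
	For $1 \leq k \leq N$ and $a \in \{0, \dots, M^{k-1} - 1\}^2$, the wire $(k, a)$ is a path of $\ell_k$ cells at the sites
	\begin{equation*}
		\big(\lfloor a z/M^k \rfloor, z\big)\,, \qquad z = M^k, M^k - 1, \dots, M^{k-1} + 1\,,
	\end{equation*}
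	where the floor is taken in each coordinate.
	At most $M^2$ wires pass through any site, so they can be given distinct cells.
	Call the first cell of a wire its \emph{gate} and the last its \emph{tip}.
	Each cell other than the gate is the successor of the previous cell, has that cell as its only predecessor, and has threshold $1$.

	For $k \geq 2$, the successor of the tip of $(k, a)$ is the gate of $(k - 1, \lfloor a/M \rfloor)$, which is at distance one.
	A gate of level $k < N$ has these $M^2$ tips as its predecessors, and its threshold $j_k$ will be chosen below.
	Gates of level $N$ have no predecessors and threshold $0$.
	The tip of the single wire of level $1$ has no successor.
	All other cells are inactive, and all bits start at $0$.
	This defines $\sigma_N$.

	Consider the subsystem formed by one wire of level $k$ and all the wires that feed into it, directly or indirectly, with the successor of its tip held at $0$.
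	Let $T_k$ be the first time at which this tip has bit $1$.
	The law of $T_k$ has no atoms.
	We choose the thresholds, by downward induction on $k$, so that
	\begin{equation}\label{eq:window}
		\PP(T_k \in I_k) \geq 1 - \delta \quad \text{for some closed interval $I_k \subset [0, \infty)$ of length $W_k$.}
	\end{equation}

	\emph{A single wire.}
	The cells of a wire that have bit $1$ always form an initial segment.
	Its length $X \in \{0, \dots, \ell_k\}$ increases at rate $1$ and decreases at rate $q$, except that moves between $0$ and $1$ also require the threshold of the gate to be met.

	Start at the first flip of the gate, and compare $X$ with a walk on $\ZZ$ that has the same rates and starts at $1$.
	With probability $1 - q$ the walk never visits $0$, and then the two agree until they reach $\ell_k$.
	The walk's hitting time of $\ell_k$ has variance $(\ell_k - 1)(1 + q)/(1 - q)^3 \leq 12 \ell_k$.
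	By Chebyshev's inequality, with probability at least $1 - \delta/2$, the delay between the first flip of the gate and $T_k$ lies in a fixed interval of length
	\begin{equation}\label{eq:delay}
		14 \sqrt{\ell_k/\delta}\,.
	\end{equation}

	After time $T_k$, the process $\ell_k - X$ agrees with a queue with arrival rate $q$ and service rate $1$, started empty, until the queue reaches $\ell_k$.
	The queue is dominated by its stationary version, which is at least $i$ with probability $q^i$.
	So it reaches $\ell_k$ within time $W_k + \tau$ with probability at most $(1 + W_k + \tau) q^{\ell_k}$.
	Likewise, it is nonempty at some point of a given interval of length $\tau$ with probability at most $(1 + \tau) q$.
	By~\eqref{eq:q} and the strong Markov property, \eqref{eq:window} therefore implies
	\begin{equation}\label{eq:persist}
		\PP(\text{the tip has bit $1$ throughout } [u, u + \tau]) \geq \PP(T_k \leq u) - 2 \delta \qquad \forall u \in I_k\,.
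	\end{equation}

	\emph{The induction.}
	A gate of level $N$ flips by time $\tau$ with probability $1 - \delta/4$.
	Together with~\eqref{eq:delay}, this gives~\eqref{eq:window} for $k = N$.

	Suppose that~\eqref{eq:window} holds at level $k + 1$.
	Choose $u_1 < \dots < u_{m-1}$ with $\PP(T_{k+1} \leq u_i) = i/m$.
	These points lie in $I_{k+1}$, because $\delta < 1/m$.
	Hence there is an $i$ with
	\begin{equation*}
		u_{i+1} - u_i \leq \frac{W_{k+1}}{m - 2} \leq \frac{W_k}{2}\,.
	\end{equation*}
	Set $j_k = (i + \frac 12) M^2/m$, which is an integer.

	Until a gate of level $k$ first flips, its $M^2$ inputs evolve as independent copies of the subsystem of level $k + 1$.
	Let these copies run for all time.
	In each copy, the tip has flipped by time $u_i$ with probability $i/m$.
	By~\eqref{eq:persist}, it has bit $1$ throughout $[u_{i+1}, u_{i+1} + \tau]$ with probability at least $(i + \frac 34)/m$.
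	By Hoeffding's inequality, outside an event of probability $2 e^{-n^2/8} \leq \delta/4$, the threshold is not met before time $u_i$ and is met throughout $[u_{i+1}, u_{i+1} + \tau]$.
	The gate's own clock rings in the latter interval with probability $1 - \delta/4$.
	Thus the first flip of the gate lies in $[u_i, u_{i+1} + \tau]$ with probability at least $1 - \delta/2$.
	Adding the delay~\eqref{eq:delay}, we find that with probability at least $1 - \delta$, the time $T_k$ lies in a fixed interval of length
	\begin{equation*}
		W_k/2 + \tau + 14 \sqrt{\ell_k/\delta} \leq W_k\,.
	\end{equation*}
	This proves~\eqref{eq:window}.

	\emph{Conclusion.}
	The subsystem of level $1$ is the whole system.
	Let $E$ be the event that its tip has bit $1$, where the same cell is used for this tip for every $N$.
	Write $I_1 = [t_N, t_N + s]$; the length $s = W_1$ does not depend on $N$.
	By~\eqref{eq:window} and~\eqref{eq:persist}, the event $E$ has probability at most $\delta$ at time $t_N$, and at least $1 - 3 \delta$ at time $t_N + s$.
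	The difference is at least $1/2$.

	Before the last tip can flip, the $M^N - 1$ cells of some path from a gate of level $N$ must flip in order.
	The probability that this happens by a fixed time $u$ is at most $M^{2N} u^{M^N - 1}/(M^N - 1)!$, which tends to zero.
	Hence $t_N \to \infty$.
	The final assertion of the theorem follows from the Feller property.
\end{proof}

\end{document}
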